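\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=red,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[The $C^r$ closing lemma]{The $C^r$ closing lemma for conservative partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $C^r$ closing lemma, $2\le r\le\infty$, for volume-preserving and for symplectic partially hyperbolic diffeomorphisms. The center may have any dimension, and no bunching or coherence is assumed. Moreover, finitely many points of an accessibility class can be placed on one periodic orbit by a $C^r$-small perturbation. This follows from a result about all conservative diffeomorphisms: $C^r$-generically, almost every point with a nonzero Lyapunov exponent is a limit of periodic points.
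\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\ge2$ with a Riemannian metric and a smooth form $\omega$, which is either a volume form or a symplectic form. Let $m$ be the volume associated with $\omega$, normalized to be a probability. A diffeomorphism is \emph{conservative} if it preserves $\omega$, and $\Diff^r_\omega(M)$ is the space of conservative $C^r$ diffeomorphisms with the $C^r$ topology.

A partially hyperbolic diffeomorphism $f$ preserves a splitting
$$TM=E^s\oplus E^c\oplus E^u$$
whose extreme bundles are tangent to invariant foliations $W^s$ and $W^u$; the definition is recalled in Section~\ref{s.prelim}. The \emph{accessibility class} $AC(x)$ consists of the points that can be reached from $x$ along finitely many leaves of these two foliations. If there is only one class, $f$ is \emph{accessible}.

Rodriguez Hertz and V\'asquez \cite{RHV} described these classes for dynamically coherent diffeomorphisms with two-dimensional center: they are immersed manifolds, of class $C^1$ under a bunching condition. We study their relation with periodic orbits. The possible absence of such orbits is a recurring difficulty in the subject. It is a separate case in the proof that accessibility is dense when $\dim E^c=1$ \cite{HHU}, and it is the topic of \cite{FU}. In \cite[Section 5]{RHV}, perturbations are made along minimal sets, which always exist. To our knowledge, when $\dim E^c\ge2$ it was not known in general whether a $C^2$-small perturbation can create even one periodic point. This is an instance of the conservative closing problem.

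\begin{problem}[cf.\ \cite{Smale}, Problem 10]\label{prob}
Let $2\le r\le\infty$, $f\in\Diff^r_\omega(M)$ and $x\in M$. Is $x$ periodic for conservative diffeomorphisms arbitrarily $C^r$-close to $f$?
\end{problem}

Our first result needs no partial hyperbolicity.

\begin{maintheorem}\label{thmA}
Let $2\le r\le\infty$. For every $f$ in a residual subset of $\Diff^r_\omega(M)$, $m$-almost every point either has all its Lyapunov exponents equal to zero, or belongs to the closure of the set of periodic points of $f$.
\end{maintheorem}

When \emph{no} exponent vanishes, periodic points are provided by Katok's theorem \cite{Katok}, with no perturbation. In Theorem~\ref{thmA} a single nonzero exponent is enough, and nothing is assumed about the dynamics in the neutral directions.

The second result answers Problem~\ref{prob} for every diffeomorphism with a dominated splitting, and in particular for every partially hyperbolic one.

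\begin{maintheorem}\label{thmB}
Let $2\le r\le\infty$, and let $f\in\Diff^r_\omega(M)$ have a dominated splitting.
\begin{enumerate}
\item Generic diffeomorphisms in a neighborhood of $f$ in $\Diff^r_\omega(M)$ have dense periodic points. Every $x\in M$ is periodic for conservative diffeomorphisms arbitrarily $C^r$-close to $f$.
\item If $f$ is partially hyperbolic and $x_1,\dots,x_l$ belong to one accessibility class of $f$, then there are conservative diffeomorphisms arbitrarily $C^r$-close to $f$ for which $x_1,\dots,x_l$ lie on a single periodic orbit.
\end{enumerate}
\end{maintheorem}

Thus, if $f$ is accessible, any finite subset of $M$ can be made part of a periodic orbit. In Section~\ref{s.further} we also show that, generically, an ergodic volume with positive entropy is a limit of periodic measures.

For $r=1$ the closing lemma is due to Pugh \cite{Pugh}, and to Pugh and Robinson \cite{PR} in the conservative case. In high regularity it fails for some Hamiltonian flows, by examples of Herman \cite{Herman}. On surfaces, the smooth conservative case was settled with spectral invariants by Asaoka and Irie \cite{AI}, Cristofaro-Gardiner, Prasad and Zhang \cite{CGPZ}, and Edtmair and Hutchings \cite{EH}. Two earlier results are closest to Theorem~\ref{thmB}. Gan and Shi \cite{GS} proved the $C^r$ closing lemma for partially hyperbolic diffeomorphisms with one-dimensional center, conservative or not. Xia and Zhang \cite{XZ} treated symplectic diffeomorphisms with two-dimensional center that are close to a product.

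The obstacle in the $C^r$ topology is that a jump of size $\delta$ requires a ball of radius much larger than $\delta^{1/r}$ which the rest of the orbit avoids. The pigeonhole principle gives a return with precision $\delta$ only in time $\delta^{-n}$, and this is too long to leave such a ball free. We therefore perturb twice. The first perturbation is random and is made at a scale $\rho$. After it, short orbits connect a proportion of all pairs of $\delta$-cubes which is a fixed power of $\rho$, although $\delta$ is an arbitrarily large power of $\rho$. A dense directed graph has short cycles. So there are periodic pseudo-orbits whose jumps are far smaller than the spacing of their points, and the second perturbation closes one of them.

Several ingredients adapt known ideas. Estimating pairs of orbits under many independent local perturbations is in the spirit of Tsujii \cite{Tsujii}; see also \cite{KH,LZ}. Lemma~\ref{l.return} is a version of the return time theorem of Ornstein and Weiss \cite{OW} that is uniform under perturbation. Working at continuity points of a semicontinuous invariant is a device of Ma\~n\'e and Bochi \cite{Bochi}. Lemma~\ref{l.brin} is Brin's argument for transitivity \cite{Brin}.

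\section{Preliminaries}\label{s.prelim}

A \emph{dominated splitting} for $f$ is a continuous invariant splitting $TM=E\oplus F$ into nonzero bundles such that, for some $\ell\ge1$,
$$\|Df^\ell u\|\le\tfrac12\|Df^\ell v\|\qquad\text{for all unit vectors }u\in E(x),\ v\in F(x).$$
The diffeomorphism is \emph{partially hyperbolic} if there is an invariant splitting $E^s\oplus E^c\oplus E^u$ such that $E^s\oplus(E^c\oplus E^u)$ and $(E^s\oplus E^c)\oplus E^u$ are dominated, and some iterate of $Df$ contracts $E^s$ and expands $E^u$. Both properties are $C^1$-open.

Fix a smooth triangulation of $M$ so fine that each closed simplex lies in a chart in which $\omega$ has constant coefficients and $m$ is Lebesgue measure. Such charts exist by the theorems of Moser and Darboux. Let $\cP_1,\cP_2,\dots$ be the partitions, modulo null sets, into the open $n$-simplices of its successive barycentric subdivisions. The letter $\cP$ always denotes one of them, and each of its elements is given one of the above charts. Let $\partial\cP$ be the union of the boundaries of its elements. The $s$-neighborhood of $\partial\cP$ has measure $O(s)$.

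Let $g$ be conservative. The \emph{$g$-name} of $x$ on a set of times is the sequence of elements of $\cP$ containing the points $g^jx$ at those times. We write
$$\cP^\ell_g=\bigvee_{j=0}^{\ell-1}g^{-j}\cP,\qquad I^\ell_g(x)=-\log m\big(\cP^\ell_g(x)\big),\qquad H(\cP^\ell_g)=\int I^\ell_g\,dm,$$
and $h(g,\cP)=\inf_\ell H(\cP_g^\ell)/\ell$. Since $m(\partial\cP)=0$, each $H(\cP^\ell_g)$ is continuous in $g$ for the $C^0$ topology. Hence \emph{$g\mapsto h(g,\cP)$ is upper semicontinuous}.

We use the standard fact that
\begin{equation}\label{e.cond}
H(\cP^\ell_g\mid\mathcal Q)\ge \ell\,h(g,\cP)
\end{equation}
if $\mathcal Q$ is the partition by names on a finite set of times that are all negative, or all at least $\ell$. We also need two classical theorems. For an invariant set $Y$ of positive measure, $m_Y$ denotes the normalized restriction of $m$.

\begin{theorem}[Shannon--McMillan--Breiman, see \cite{Parry}]\label{t.smb}
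The functions $I^\ell_g/\ell$ converge almost everywhere and in $L^1$ to a $g$-invariant function $h^\cP_g$ with values in $[0,\log\#\cP]$. For every $g$-invariant set $Y$ of positive measure, $\int_Yh_g^\cP\,dm=m(Y)\,h_{m_Y}(g,\cP)$.
\end{theorem}

\begin{theorem}[Pesin \cite{Pesin}, see also \cite{ManeP}]\label{t.pesin}
Let $g$ be a $C^2$ diffeomorphism and $\mu\ll m$ an invariant probability. Then $h_\mu(g)$ is the integral, with respect to $\mu$, of the sum of the positive Lyapunov exponents.
\end{theorem}

\begin{lemma}\label{l.pesin}
Let $f\in\Diff^2_\omega(M)$. For almost every $x$ having a nonzero Lyapunov exponent, $h_f^{\cP_i}(x)>0$ for some $i$.
\end{lemma}

\begin{proof}
The exponents add up to zero, so such a point has a positive exponent. Let $Y$ be the invariant set of points with a positive exponent at which every $h_f^{\cP_i}$ vanishes. If $m(Y)>0$, then $h_{m_Y}(f)=\lim_ih_{m_Y}(f,\cP_i)=0$, contradicting Theorem~\ref{t.pesin}.
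\end{proof}

Two elementary inequalities will be used. First, let $\alpha$ be a finite partition, and let $q$ assign to its atoms nonnegative numbers of sum at most $1$. Summing over the atoms concerned gives
\begin{equation}\label{e.code}
m\{x:\ -\log m(\alpha(x))>-\log q(\alpha(x))+t\}\le e^{-t}.
\end{equation}
Second, let $\alpha$ and $\mathcal Q$ be finite partitions, and let $\mathcal E$ be a set of pairs of atoms. Then
\begin{equation}\label{e.mutual}
\Big(\sum_{(a,b)\in\mathcal E}m(a\cap b)\Big)\log\frac1{\sum_{(a,b)\in\mathcal E}m(a)m(b)}\le H(\alpha)-H(\alpha\mid\mathcal Q)+\log2 .
\end{equation}
Indeed, $H(\alpha)-H(\alpha\mid\mathcal Q)$ is the relative entropy of the joint law with respect to the product law, and it does not increase when we only record whether the pair is in $\mathcal E$.

Finally we describe the local perturbations. Cubes are taken in the fixed charts, and $|\cdot|$ is the maximum norm. The \emph{core} of a cube of side $s$ is the set of its points at distance at least $s^2$ from the boundary.

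\begin{lemma}\label{l.push}
Let $r\ge1$ be finite. Let $B$ be a cube of small side $s$, and let $|w|\le s^{2r+3}$. There is $\pi_{B,w}\in\Diff^\infty_\omega(M)$, depending smoothly on $w$ and supported in the interior of $B$, which is the translation by $w$ on the core of $B$. Any composition of such maps on disjoint cubes of side $s$ is at $C^r$-distance at most $C_1s$ from the identity, where $C_1$ does not depend on $s$.
\end{lemma}

\begin{proof}
Choose $\chi$ supported in the interior of $B$, equal to $1$ at distance at least $s^2/2$ from the boundary, with $\|\chi\|_{C^{r+1}}=O(s^{-2r-2})$. The constant form $\iota_w\omega$ has a primitive $\alpha_w$ which is linear in $w$ and has affine coefficients vanishing at the center of $B$. Define a vector field $V$ by $\iota_V\omega=d(\chi\alpha_w)$. It preserves $\omega$, it equals $w$ in the interior of $\{\chi=1\}$, and $\|V\|_{C^r}=O(s)$. Let $\pi_{B,w}$ be its time-one map.
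\end{proof}

We call $\pi_{B,w}$ a \emph{push}. A periodic point $p$ of period $\ell$ is \emph{nondegenerate} if $1$ is not an eigenvalue of $Dg^\ell(p)$. Such a point persists under $C^1$-small perturbations.

Any periodic point can be made nondegenerate by composing $g$ with a smooth conservative diffeomorphism that is $C^\infty$-close to the identity and preserves the orbit. Indeed, cutting off linear vector fields as above replaces $Dg^\ell(p)$ by $A\,Dg^\ell(p)$, for any $A$ near the identity in the special linear or symplectic group. On this connected group, $\det(A\,Dg^\ell(p)-I)$ is a nonzero analytic function of $A$.

\section{Proof of Theorem \ref{thmA}}

The theorem will be deduced from the following perturbation result.

\begin{proposition}\label{p.main}
Let $r\ge1$ be finite, let $f\in\Diff^1_\omega(M)$, and let $U\subset M$ be open. Assume that
\begin{enumerate}
\item[(a)] $h(f\circ T,\cP)\to h(f,\cP)$ as $T\in\Diff^\infty_\omega(M)$ tends to the identity in the $C^r$ topology;
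\item[(b)] $h_f^\cP>0$ on a subset of $U$ of positive measure.
\end{enumerate}
Then there are $S,T\in\Diff^\infty_\omega(M)$, arbitrarily $C^r$-close to the identity, such that $S\circ f\circ T$ has a periodic point in $U$.
\end{proposition}

Until the end of its proof, write $h=h^\cP_f$. Choose $h_0>0$ such that the $f$-invariant set $R=\{h\ge h_0\}$ satisfies $m(R\cap U)>0$.

The parameter $\rho$ is a negative power of $2$ that tends to $0$. We call $g$ \emph{admissible} if $g=f\circ T$, where $T\in\Diff^\infty_\omega(M)$ is at $C^r$-distance at most $C_1\rho$ from the identity. All estimates below are uniform over admissible $g$. A property holds for \emph{most} points of a set if it fails on a subset of measure $o(1)$ as $\rho\to0$. By (a),
\begin{equation}\label{e.cont}
h(g,\cP)=h(f,\cP)+o(1).
\end{equation}

Let $\Lambda\ge2$ bound the Lipschitz constants of $g$ and $g^{-1}$ for all admissible $g$, and put
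$$k=\Big\lfloor\frac{\log(1/\rho)}{4\log\Lambda}\Big\rfloor,\qquad \kappa=\frac{h_0}{20\log\Lambda}.$$
Then $\Lambda^k\le\rho^{-1/4}$, so $d(g^jx,f^jx)=O(\rho^{3/4})$ for $0\le j\le k$. It follows that most points have the same $f$-name and $g$-name on $[0,k)$.

Also, $f^{-k}g^k$ preserves $m$ and is uniformly $O(\rho^{1/2})$-close to the identity. If $\varphi$ is bounded and $f$-invariant, then $\varphi\circ g^k=\varphi\circ f^{-k}g^k$. Approximating $\varphi$ in $L^1$ by continuous functions, we obtain for each fixed $J\in\Z$
\begin{equation}\label{e.inv}
\|\varphi\circ g^{Jk}-\varphi\|_{L^1}=o(1).
\end{equation}
We apply this to $h$ and to the indicator function of $R$.

The first two lemmas show that admissible maps keep the entropy of $f$ well beyond the time $k$ for which their orbits follow those of $f$.

\begin{lemma}\label{l.info}
For each fixed integer $J\ge1$, we have $\|I_g^{Jk}/(Jk)-h\|_{L^1}=o(1)$. In particular, $m(\cP^{Jk}_g(x))\le e^{-h_0Jk/2}$ for most $x\in R$.
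\end{lemma}

\begin{proof}
Cut a name of length $Jk$ into $J$ blocks of length $k$. Let $q$ be the product of the measures of the atoms of $\cP^k_f$ having these blocks as names. This defines a probability vector on names. For most $x$, its value on the $g$-name of $x$ satisfies
$$-\log q=\sum_{i=0}^{J-1}I^k_f(g^{ik}x)=k\sum_{i=0}^{J-1}h(g^{ik}x)+o(k)=Jk\,h(x)+o(k),$$
by Theorem~\ref{t.smb}, the invariance of $m$ and \eqref{e.inv}. Inequality \eqref{e.code} with $t=\sqrt k$ gives $I_g^{Jk}/(Jk)\le h+o(1)$ at most points.

The same inequality with the uniform vector shows that the positive part of $I^{Jk}_g/(Jk)-\log\#\cP$ has integral at most $1/(Jk)$. Hence the positive part of $I_g^{Jk}/(Jk)-h$ has integral $o(1)$. On the other hand, by \eqref{e.cont},
$$\int\Big(\frac{I^{Jk}_g}{Jk}-h\Big)dm\ge h(g,\cP)-h(f,\cP)=o(1).$$
So the negative part has integral $o(1)$ as well.
\end{proof}

\begin{lemma}\label{l.return}
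Fix an integer $J\ge1$. Most $x\in R$ satisfy
$$d(g^jx,x)>\rho^{J/2}\qquad\text{for all }0<|j|\le\rho^{-\kappa J}.$$
\end{lemma}

\begin{proof}
Put $\ell=Jk$ and $t=\lfloor\rho^{-\kappa J}\rfloor$. For small $\rho$ we have $t\le e^{h_0\ell/4}$. For most $x$, all the points $g^ix$ with $|i|\le\ell$ are at distance more than $\rho^{J/4}$ from $\partial\cP$. We consider only such $x$.

Suppose that $d(g^{-j}x,x)\le\rho^{J/2}$ for some $1\le j\le t$. As $\Lambda^\ell\le\rho^{-J/4}$, the points $x$ and $g^{-j}x$ have the same name on $[0,\ell)$. The name of $x$ on $[0,\ell)$ is then the periodic continuation of its name on $[-j,0)$.

Let $\alpha=\cP_g^\ell$, and let $\mathcal Q$ be the partition by names on $[-t,0)$. Let $\mathcal E$ be the set of pairs of atoms $(a,b)$ such that $m(a)\le e^{-h_0\ell/2}$ and $a$ is one of the at most $t$ periodic continuations determined by $b$. Then
$$\sum_{(a,b)\in\mathcal E}m(a)m(b)\le te^{-h_0\ell/2}\le e^{-h_0\ell/4}.$$
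By Lemma~\ref{l.info}, \eqref{e.cond} and \eqref{e.cont},
$$H(\alpha)-H(\alpha\mid\mathcal Q)\le\ell\big(h(f,\cP)+o(1)\big)-\ell\,h(g,\cP)=o(\ell).$$
So \eqref{e.mutual} shows that $(\alpha(x),\mathcal Q(x))\notin\mathcal E$ for most $x$. Since most $x\in R$ have $m(\alpha(x))\le e^{-h_0\ell/2}$, this proves the statement for negative times.

For positive times, repeat the argument with $\alpha$ the partition by names on $[-\ell,0)$ and $\mathcal Q$ the partition by names on $[0,t)$. Now $m(\alpha(x))=m(\cP^\ell_g(g^{-\ell}x))$, and $g^{-\ell}x\in R$ for most $x\in R$ by \eqref{e.inv}.
\end{proof}

We now choose the scales. Put
$$\eps=\rho^{2r+3},\qquad\eta=\eps^{n+1},\qquad t_0=\eta^{-6}.$$
Fix an even integer $J$, independent of $\rho$, so large that $\rho^{-\kappa J}\ge t_0$ and $\rho^{J/2}\le\eta^{16}$. Put
$$\sigma=\rho^{J/2},\qquad\delta=\sigma^{2r+4}.$$
Finally, fix an integer $L$ such that $e^{-h_0Lk/2}\le\delta^{2n}$ for all small $\rho$, and put $N=Lk$. Note that $N=O(\log(1/\rho))$.

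In the chart of each $P\in\cP$, consider the half-open cubes of the grid of side $\rho$ whose closures lie in $P$. We call them \emph{sites}. Their cores cover $M$ up to measure $O(\rho)$. Divide each site into cubes of side $\delta$, called \emph{cells}, and write $\Delta(x)$ for the cell containing $x$. There are at most $\delta^{-n}$ cells. Choose $C_2$ so that every site has diameter at most $C_2\rho$.

A point $x\in R\cap U$ is \emph{good} for an admissible $g$ if:
\begin{enumerate}
\item[(G1)] the points $x,gx,\dots,g^Nx$ lie in cores of sites, and their mutual distances exceed $(\Lambda+1)C_2\rho$;
\item[(G2)] $m(\cP^N_g(x))\le\delta^{2n}$;
\item[(G3)] $d(g^jy,y)>\sigma$ for $0<|j|\le t_0$, both for $y=x$ and for $y=g^Nx$.
\end{enumerate}

\begin{lemma}\label{l.good}
For every admissible $g$, most points of $R\cap U$ are good.
\end{lemma}

\begin{proof}
By \eqref{e.inv}, for most $x\in R$ the points $g^{ik}x$, $0\le i\le L$, are all in $R$. Conditions (G2) and (G3) therefore follow from Lemmas~\ref{l.info} and~\ref{l.return}. The condition on cores fails on a set of measure $O(N\rho)$.

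Suppose that $d(g^ax,g^bx)\le(\Lambda+1)C_2\rho$ with $0\le a<b\le N$. Let $ik$ be the largest multiple of $k$ not exceeding $a$, and let $y=g^{ik}x$. Iterating backwards fewer than $k$ times gives $d(y,g^{b-a}y)\le\rho^{1/2}$. Here $b-a\le N\le\rho^{-\kappa}$. Lemma~\ref{l.return} with $J=1$, applied to the $L+1$ points $g^{ik}x$, excludes this for most $x\in R$.
\end{proof}

The next lemma produces the first perturbation. Its point is that $\eta$ was chosen before $\delta$.

\begin{lemma}\label{l.spread}
There are an admissible $g$ and a set $X_0$ of good points for $g$, with $m(X_0)\ge m(R\cap U)-o(1)$, such that
\begin{equation}\label{e.flat}
m(X_0\cap\Delta\cap g^{-N}\Delta')\le\delta^{2n}/\eta\qquad\text{for all cells }\Delta,\Delta'.
\end{equation}
\end{lemma}

\begin{proof}
For each site $B$ choose $v_B$ uniformly in $[-1,1]^n$, independently. Let $T$ be the composition of the pushes $\pi_{B,\eps v_B}$. Then $g=f\circ T$ is admissible. Let $G$ be its set of good points, and let
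$$\Sigma=\sum_{\Delta,\Delta'}m(G\cap\Delta\cap g^{-N}\Delta')^2 .$$
This is the $m\times m$-measure of the set of pairs of good points $x,x'$ such that
\begin{equation}\label{e.pair}
\Delta(x)=\Delta(x'),\qquad\Delta(g^Nx)=\Delta(g^Nx').
\end{equation}
We estimate the expectation of $\Sigma$. Write $x_j=g^jx$ and $x'_j=g^jx'$.

If $x_j$ and $x_j'$ lie in the same site for all $0\le j<N$, then $x'\in\cP^N_g(x)$. By (G2), these pairs contribute at most $\delta^{2n}$.

For any other pair, let $j$ be the first time at which the sites differ, so that $1\le j<N$. Let $B$ be the site of $x_j$. By (G1), $x_j$ is the only one of $x_0,\dots,x_N$ in $B$. Moreover, \emph{none of $x_0',\dots,x_N'$ is in $B$}. Indeed, $x'_j\notin B$, and $d(x_j,x_j')\le\Lambda C_2\rho$ because the preceding points share a site. If $x_i'\in B$ for some $i\ne j$, we would get $d(x_i',x_j')\le(\Lambda+1)C_2\rho$, contrary to (G1).

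Let $g_B$ be the map obtained from $g$ by omitting the push in $B$. It preserves $m$, does not depend on $v_B$, and agrees with $g$ outside $B$. In the situation just described,
$$x_j=g_B^jx,\qquad x_N'=g_B^Nx',\qquad x_N=g_B^{N-j}(x_j+\eps v_B).$$
Hence the following two events occur:
\begin{enumerate}
\item[(i)] the $g_B$-orbit of $x$ first enters $B$ at time $j$, at a point of the core;
\item[(ii)] $g_B^{N-j}(g_B^jx+\eps v_B)\in\Delta(g_B^Nx')$.
\end{enumerate}

Now fix $x,x'$ and $j$. Event (i) does not depend on $v_B$. It is equivalent to the same statement for the $g$-orbit, so the events (i) for different sites $B$ are disjoint. Condition on all variables except $v_B$, and suppose that (i) holds. Then $g_B^jx+\eps v_B$ is uniformly distributed in a cube of side $2\eps$, while (ii) confines it to a fixed set of measure at most $\delta^n$. So (ii) has conditional probability at most $(\delta/\eps)^n$.

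Sum over $B$ and $j$, and integrate over the pairs $(x,x')$ lying in a common cell. These pairs have measure at most $\delta^n$. We obtain
$$\mathbb E\,\Sigma\le\delta^{2n}+\delta^n\,N(\delta/\eps)^n\le2N\delta^{2n}\eps^{-n}.$$
Fix values of the $v_B$ for which $\Sigma$ satisfies this bound. Remove from $G$ all the sets $G\cap\Delta\cap g^{-N}\Delta'$ of measure greater than $\delta^{2n}/\eta$, and call the remainder $X_0$. The measure removed is at most $\eta\delta^{-2n}\Sigma\le2N\eps=o(1)$. Lemma~\ref{l.good} completes the proof.
\end{proof}

From now on $g=f\circ T$ is the map given by Lemma~\ref{l.spread}. Let $X_1\subset X_0$ be any set of measure at least $m(R\cap U)/3$. For Proposition~\ref{p.main} one may take $X_1=X_0$; the extra freedom is used in Section~\ref{s.further}.

\begin{lemma}\label{l.select}
For small $\rho$, one can label each site \emph{initial}, \emph{final} or \emph{blank}, and find $X\subset X_1$ with $m(X)\ge\eta/2$, so that:
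\begin{enumerate}
\item for each $x\in X$, the site of $x$ is initial, the site of $g^Nx$ is final, and the sites of $gx,\dots,g^{N-1}x$ are blank;
\item every cell that meets $X$ meets it in measure at least $\eta\delta^n/4$, and the same holds for $Y=g^N(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the sites independently, making each one initial with probability $1/N$, final with probability $1/N$, and blank otherwise. The $N+1$ sites visited by a good point are distinct. So a point of $X_1$ satisfies (1) with probability $N^{-2}(1-2/N)^{N-1}\ge N^{-2}/10$. For some labelling, the set $X$ of points of $X_1$ satisfying (1) has measure at least $m(X_1)/(10N^2)\ge\eta$.

If a cell $\Delta$ violates (2) for $X$, remove $X\cap\Delta$ from $X$. If it violates (2) for $g^N(X)$, remove $X\cap g^{-N}\Delta$. Repeat as long as possible. Each cell is used at most once in each of the two ways. So the process stops, and the measure removed is at most $2\delta^{-n}\cdot\eta\delta^n/4=\eta/2$.
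\end{proof}

\begin{proof}[Proof of Proposition \ref{p.main}]
For $z\in Y$, let $\tau(z)\ge1$ be the first time at which the $g$-orbit of $z$ enters $X$, and put $\theta(z)=g^{\tau(z)}z$. By Lemma~\ref{l.select}(1), the first return time of $x\in X$ to $X$ is $N+\tau(g^Nx)$. The theorems of Poincar\'e and Kac show that $\tau$ is finite almost everywhere and that
\begin{equation}\label{e.kac}
\int_Y\tau\,dm\le1 .
\end{equation}

Let $K=\eta^{-4}$. Choose $z_1,\dots,z_K\in Y$ independently, according to the normalized restriction of $m$. Its density is at most $2/\eta$. For $i\ne j$, draw an arrow $i\to j$ if there is $w\in X$ with
$$w\in\Delta(\theta(z_i)),\qquad g^Nw\in\Delta(z_j).$$
We claim that each of the following holds with probability tending to $1$:
\begin{enumerate}
\item[(A)] an arrow leaves every index $i$;
\item[(B)] $\tau(z_i)\le t_0$ for every $i$;
\item[(C)] if $i\ne j$ and $0\le a\le t_0$, then $g^az_i$ is at distance more than $\sigma$ from both $z_j$ and $\theta(z_j)$.
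\end{enumerate}

For (A), condition on $z_i$. The cell $\Delta=\Delta(\theta(z_i))$ meets $X$, so $m(X\cap\Delta)\ge\eta\delta^n/4$. By \eqref{e.flat}, the set $g^N(X\cap\Delta)$ meets at least $\eta^2\delta^{-n}/4$ cells. Each of them meets $Y$ in measure at least $\eta\delta^n/4$. So each arrow $i\to j$ is present with probability at least $\eta^3/16$, independently for different $j$. Thus (A) fails with probability at most $K(1-\eta^3/16)^{K-1}=o(1)$.

By \eqref{e.kac}, (B) fails with probability at most $2K/(\eta t_0)=2\eta$.

For (C), the point $g^az_i$ is independent of $z_j$, and its density is at most $2/\eta$. So (C) fails with probability $O(K^2t_0\sigma^n/\eta)=O(\eta)$. This proves the claim.

Fix points satisfying (A), (B) and (C). By (A), the directed graph contains a cycle through distinct indices. After renumbering it is
$$1\to2\to\dots\to p\to1 .$$
We read indices modulo $p$, and let $w_i\in X$ be a point realizing the arrow $i\to i+1$.

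Call $z_i$ and $\theta(z_i)$, for $1\le i\le p$, the \emph{junctions}. They lie in cores of sites that are not blank. By (B) and (G3), the orbit segment from $z_i$ to $\theta(z_i)$ comes within $\sigma$ of each of its two endpoints only at that endpoint. Here (G3) is applied to $z_i\in g^N(X)$ and to $\theta(z_i)\in X$. By (B) and (C), this segment stays at distance more than $\sigma$ from all the other junctions.

Center at each junction a cube of side $c\sigma$, where the constant $c$ is small enough that these cubes have diameter less than $\sigma/2$. The cubes are pairwise disjoint. They contain no point $g^az_i$ with $0<a<\tau(z_i)$. Since $\sigma$ is much smaller than $\rho^2$, each lies in a site that is not blank. So they contain no point $g^aw_i$ with $0<a<N$ either.

We have
$$|w_i-\theta(z_i)|\le\delta,\qquad|z_{i+1}-g^Nw_i|\le\delta,$$
and $\delta\le(c\sigma)^{2r+3}$ for small $\rho$. Lemma~\ref{l.push} gives $S\in\Diff^\infty_\omega(M)$, supported in these cubes and $O(\sigma)$-close to the identity in the $C^r$ topology, such that
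$$S(\theta(z_i))=w_i,\qquad S(g^Nw_i)=z_{i+1}.$$
Under $S\circ g$, the point $z_i$ follows its $g$-orbit and reaches $w_i$ after $\tau(z_i)$ steps. Then $w_i$ follows its $g$-orbit and reaches $z_{i+1}$ after $N$ steps. Hence $w_1\in X\subset U$ is periodic for $S\circ g=S\circ f\circ T$. Both $S$ and $T$ tend to the identity in the $C^r$ topology as $\rho\to0$.
\end{proof}

\begin{remark}\label{r.segments}
The periodic orbit just constructed consists of segments of $g$-orbits of two alternating kinds. Those of the first kind start in $X_1$ and have length $N$. Those of the second kind start in $g^N(X_1)$.
\end{remark}

Proposition~\ref{p.main} requires a finite $r$. The next lemma lets us include $r=\infty$.

\begin{lemma}\label{l.smooth}
Let $2\le r\le\infty$, and let $f$ be a continuity point of $h(\cdot,\cP)$ on $\Diff^r_\omega(M)$. Let $\mathcal V$ be a neighborhood of $f$ in this space, and let $\beta>0$. There are a finite $r'$ and diffeomorphisms $f'\in\Diff^{r'}_\omega(M)$, arbitrarily $C^0$-close to $f$, such that:
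\begin{enumerate}
\item $f'$ satisfies hypothesis \textup{(a)} of Proposition~\ref{p.main} for $r'$;
\item $h(f',\cP)\ge h(f,\cP)-\beta$;
\item $S\circ f'\circ T$ is a $C^1$-limit of elements of $\mathcal V$ whenever $S,T\in\Diff^\infty_\omega(M)$ are sufficiently $C^{r'}$-close to the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
If $r$ is finite, take $r'=r$ and $f'=f$. Let $r=\infty$. For finite $r'$, let $\mathcal D$ be the closure of $\Diff^\infty_\omega(M)$ in $\Diff^{r'}_\omega(M)$. It is a Baire space, and it is invariant under composition with smooth conservative diffeomorphisms.

For some $r'\ge1$ there is an open neighborhood $\mathcal W$ of $f$ in $\mathcal D$ whose smooth elements belong to $\mathcal V$ and satisfy the inequality in (2). By upper semicontinuity, every element of $\mathcal W$ satisfies it. The continuity points of $h(\cdot,\cP)$ on $\mathcal D$ are dense, and any one of them in $\mathcal W$ has the three properties.
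\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix a countable basis of open sets of $M$. For $U$ in this basis, let $\mathcal O_U\subset\Diff^r_\omega(M)$ be the open set of diffeomorphisms with a nondegenerate periodic point in $U$. Let $\mathcal G$ be the set of $f$ that are continuity points of every $h(\cdot,\cP_i)$ and lie in the boundary of no $\mathcal O_U$. It is residual, since the functions $h(\cdot,\cP_i)$ are upper semicontinuous.

Let $f\in\mathcal G$. It is enough to show that $f\in\overline{\mathcal O_U}$ whenever $U$ contains a positive measure set of points with a nonzero exponent. Indeed, this implies $f\in\mathcal O_U$. So the periodic points accumulate on the whole support of the restriction of $m$ to the set of such points.

By Lemma~\ref{l.pesin}, for some $\cP=\cP_i$ we have $3\beta:=\int_Uh_f^\cP\,dm>0$. By Theorem~\ref{t.smb} there is $\ell$ such that the inequality
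\begin{equation}\label{e.outside}
\frac1\ell\int_{M\setminus U}I^\ell_{g}\,dm<h(f,\cP)-2\beta
\end{equation}
holds for $g=f$. It then holds for every conservative $g$ that is $C^0$-close to $f$. Given a neighborhood $\mathcal V$ of $f$, take $f'$ as in Lemma~\ref{l.smooth} and satisfying \eqref{e.outside}.

We check hypothesis (b) for $f'$. If it failed, the $f'$-invariant set $Y=\{h^\cP_{f'}>0\}$ would be contained in $M\setminus U$ up to a null set. It has positive measure, since $h(f',\cP)\ge h(f,\cP)-\beta\ge2\beta$. By Theorem~\ref{t.smb} and Jensen's inequality,
$$h(f',\cP)=m(Y)h_{m_Y}(f',\cP)\le\frac{m(Y)}\ell H_{m_Y}(\cP^\ell_{f'})\le\frac1\ell\int_YI^\ell_{f'}\,dm<h(f,\cP)-2\beta .$$
This contradicts Lemma~\ref{l.smooth}(2).

Proposition~\ref{p.main} now gives $S\circ f'\circ T$ with a periodic point in $U$. After a small change of $S$ this point is nondegenerate. By Lemma~\ref{l.smooth}(3), it persists for some element of $\mathcal V$. Hence $f\in\overline{\mathcal O_U}$.
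\end{proof}

\section{Proof of Theorem \ref{thmB}}

Accessibility enters through the following lemma, which is essentially due to Brin \cite{Brin}.

\begin{lemma}\label{l.brin}
Let $f$ be conservative and partially hyperbolic. Let $V_1,\dots,V_l$ be open sets that meet one accessibility class. Then some orbit of $f$ meets all of them.
\end{lemma}

\begin{proof}
We first show that the closure of an open invariant set $O$ is a union of accessibility classes. Let $x\in O$ be forward recurrent, and let $y\in W^s(x)$. The forward orbit of $y$ accumulates on $x$, so $y\in O$. Such points $x$ are dense in $O$ by Poincar\'e recurrence, and $W^s$ is a continuous foliation. Hence $\overline O$ is saturated by $W^s$. The same argument for $f^{-1}$ shows that it is saturated by $W^u$.

Let $A$ be the given class, and choose $x_i\in A\cap V_i$. Define open invariant sets by
$$O_0=M,\qquad O_i=O_{i-1}\cap\bigcup_{j\in\Z}f^j(V_i).$$
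If $A\subset\overline{O_{i-1}}$, then $x_i\in\overline{O_{i-1}\cap V_i}\subset\overline{O_i}$, and therefore $A\subset\overline{O_i}$. By induction $O_l$ is nonempty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Every conservative $g$ near $f$ has a dominated splitting $E\oplus F$. The Lyapunov exponents along $E$ are strictly smaller than those along $F$, so almost every point has a nonzero exponent. By Theorem~\ref{thmA}, the periodic points of $g$ are dense whenever $g$ belongs to the residual set $\mathcal G$ and is close to $f$. This is the first assertion of (1).

We prove the remaining assertions together. Let $x_1,\dots,x_l$ be distinct points as in (2), or let $l=1$ and $x_1=x$ in the case of (1). Let $V_i$ be a small ball about $x_i$. Some finite orbit segment of $f$ meets every $V_i$. This is Lemma~\ref{l.brin} in case (2), and it is trivial when $l=1$.

The same is then true for all nearby orbit segments of all maps $C^0$-close to $f$. Choose $g\in\mathcal G$ as close to $f$ as we wish. Since its periodic points are dense, $g$ has a periodic orbit containing points $p_i\in V_i$ for all $i$.

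Using pushes in fixed disjoint cubes centered at the $x_i$, we find $\Psi\in\Diff^\infty_\omega(M)$ with $\Psi(p_i)=x_i$. As the radii of the $V_i$ tend to $0$, $\Psi$ tends to the identity in the $C^\infty$ topology. So $\Psi\circ g\circ\Psi^{-1}$ is conservative and arbitrarily $C^r$-close to $f$, and it has a periodic orbit containing $x_1,\dots,x_l$.
\end{proof}

\section{Some further properties of periodic orbits}\label{s.further}

Throughout this section $2\le r\le\infty$. For generic diffeomorphisms, accessibility classes are traced by periodic orbits with no perturbation.

\begin{proposition}
For a generic partially hyperbolic $f\in\Diff^r_\omega(M)$, every $x\in M$ and every $s>0$, there is a periodic orbit whose $s$-neighborhood contains $AC(x)$. In particular, if such an $f$ is accessible, then $M$ is a Hausdorff limit of periodic orbits.
\end{proposition}

\begin{proof}
Cover $\overline{AC(x)}$ by finitely many open balls of radius $s/2$ centered in $AC(x)$. By Lemma~\ref{l.brin}, the open set of points whose orbit meets all these balls is nonempty. By Theorem~\ref{thmB}(1), it contains a periodic point.
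\end{proof}

The construction also controls the distribution of the periodic orbit. This gives, for the volume, a $C^r$ counterpart of Ma\~n\'e's ergodic closing lemma \cite{ManeE}.

\begin{proposition}\label{p.equi}
For every $f$ in a residual subset of $\Diff^r_\omega(M)$, the following holds. If $m$ is ergodic for $f$ and has positive entropy, then $m$ is a weak$^*$ limit of invariant probabilities supported on periodic orbits of $f$.
\end{proposition}

\begin{proof}
Let $\varphi$ range over the finite tuples from a countable dense set of continuous functions with zero mean, and let $\beta$ range over the positive rationals. Let $\mathcal O_{\varphi,\beta}$ be the open set of diffeomorphisms having a nondegenerate periodic orbit on which the average of $\varphi$ has norm less than $2\beta$. Remove from $\mathcal G$ the boundaries of these sets. It is enough to show that an ergodic $f\in\mathcal G$ with positive entropy belongs to $\overline{\mathcal O_{\varphi,\beta}}$ for every $\varphi$ and all small $\beta$.

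Choose $\cP$ with $h_1:=h(f,\cP)>0$. Put $c_0=h_1/(4\log\#\cP)$, and let $\beta<c_0/4$. By ergodicity there is $N_0$ such that the function
$$\psi_g=\Big|\frac1{N_0}\sum_{j=0}^{N_0-1}\varphi\circ g^j\Big|$$
has integral less than $\beta^2$ for $g=f$, and hence for all $g$ that are $C^0$-close to $f$. For such conservative $g$, apply the maximal ergodic inequality to $\psi_g$. It gives a set $Z_g$ with $m(Z_g)\le\beta$ such that
\begin{equation}\label{e.max}
\Big|\sum_{j=0}^{\ell-1}\varphi(g^jx)\Big|\le\beta\ell+2N_0\|\varphi\|_\infty\qquad\text{for all }x\notin Z_g,\ \ell\ge1.
\end{equation}

Given a neighborhood $\mathcal V$ of $f$, take $f'$ from Lemma~\ref{l.smooth}, close to $f$ and with $h(f',\cP)\ge h_1/2$. The set $R=\{h^\cP_{f'}\ge h_1/4\}$ has measure at least $c_0$. Run the proof of Proposition~\ref{p.main} for $f'$, with $U=M$ and
$$X_1=X_0\setminus(Z_g\cup g^{-N}Z_g).$$
This choice is allowed, since $m(X_1)\ge m(R)-2\beta-o(1)\ge m(R)/3$.

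By Remark~\ref{r.segments} and \eqref{e.max}, the average of $\varphi$ on the resulting periodic orbit has norm at most $\beta+4N_0\|\varphi\|_\infty/N$. This is less than $2\beta$ for small $\rho$. Making the orbit nondegenerate and using Lemma~\ref{l.smooth}(3), we find an element of $\mathcal V\cap\mathcal O_{\varphi,\beta}$.
\end{proof}

Accessible, center bunched, volume-preserving $C^2$ diffeomorphisms are ergodic by the theorem of Burns and Wilkinson \cite{BW}, and they have positive entropy by Theorem~\ref{t.pesin}. So Proposition~\ref{p.equi} applies to the generic elements of any open set of such diffeomorphisms.

\begin{remark}
Problem~\ref{prob} is not settled here in full. The method gives nothing where all Lyapunov exponents vanish, and it uses the invariant volume in an essential way. We also do not know whether hypothesis (a) can be dropped from Proposition~\ref{p.main}. That would give a closing lemma for every conservative diffeomorphism with positive entropy, and not only for generic ones and those with a dominated splitting.
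\end{remark}

\end{document}
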